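\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
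\newcommand{\one}{\mathbf{1}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\fw}{\mathrm{fw}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{{\textstyle\bigwedge}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Rational curves and the cohomology of quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

The coefficients of the tropical vertex have been computed twice, with rather
different answers. Reineke \cite{R10} found Euler characteristics of moduli
spaces of quiver representations. Gross, Pandharipande and Siebert \cite{GPS}
found counts of rational curves on toric surfaces. So these numbers agree, see
\cite{GP}, Corollary 3, a fact now known as the GW/quiver correspondence. It is
an awkward kind of theorem. A finite set of curves has as many elements as a
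variety of large dimension has cohomology classes, and the proof does not say
what one has to do with the other. The purpose of this note is to supply the
missing geometry: the scheme of curves is a flat deformation of the spectrum of
the cohomology ring.

The correspondence was refined in \cite{RW}, extended to Betti numbers and to
log Calabi--Yau surfaces with acyclic quiver in \cite{B20}, and carried to
higher dimension in \cite{AB}. In each case both sides are compared with a
scattering diagram. A direct geometric relation was sought in \cite{St} and
\cite{RSW} by matching torus fixed points with tropical curves. This succeeded
in families of examples, and the general case was left open. A further
comparison, through Jeffrey--Kirwan residues, is made in \cite{OS}. We shall
instead keep the algebraic curves, and look at the functions on their moduli
space.

Here is the setting. Fix finitely many primitive vectors $v_i\in\ZZ^2$, with
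repetitions allowed, which span $\RR^2$ and lie in an open half-plane. Fix
positive integers $d_i$. Put $v(e)=\sum e_iv_i$, and write $v(d)=-wv_{\out}$
with $w>0$ and $v_{\out}$ primitive. Take a smooth projective complex toric
surface whose fan contains the rays of $v_{\out}$ and the $v_i$. Blow up
distinct points $p_i$, with $p_i$ in the open orbit of the divisor of $v_i$.
We obtain a surface $Y$ with exceptional curves $E_i$. Let $D$ be the strict
transform of the toric boundary, and $D_{\out}$ its component for $v_{\out}$.
We are interested in maps $f:\PP^1\to Y$ which have degree $d_i$ on $E_i$ and
meet $D$ only at $f(\infty)\in D_{\out}$, with contact order $w$.

There are just $w$ possibilities for the point $f(\infty)$, see
\eqref{eq:menelaus}. Let $\cE$ be the set of $e\neq 0,d$ with $0\le e_i\le d_i$
and $v(e)$ parallel to $v_{\out}$. Each $e\in\cE$ has its own list of possible
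contact points. We call one of the $w$ points \emph{primitive} if it is on none
of these lists. Such points exist when the $p_i$ are general. Fix a primitive
point $P$ and a local equation for $D_{\out}$ at $P$. We ask that the
coordinate $t$ on $\AA^1\subset\PP^1$ be such that this equation pulls back to
$t^{-w}+O(t^{-w-1})$, and such that the points of $f^*\sum E_i$ add up to zero.
This determines $t$ up to $\mu_w$. Let $Z$ be the scheme of maps through $P$
normalized in this way. The divisor $f^*E_i$ is cut out by a monic polynomial
$A_i(t)$. Give the coefficient of $t^{d_i-k}$ in $A_i$ degree $k$, and let
$F_k\subseteq\cO(Z)$ be the space of polynomials of degree at most $k$ in these
coefficients.

On the other side, let $Q$ be the quiver with $\max(\det(v_i,v_j),0)$ arrows
from $i$ to $j$. Let $M$ be the moduli space of its representations of
dimension $d$ which are semistable for the weight $\kappa_i=\det(v_i,v(d))$.

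\begin{theorem}\label{thm:main}
The scheme $Z$ is finite, and every map in $Z$ is birational onto its image.
Moreover:
\begin{enumerate}
\item $Z$ is empty if there is no stable representation of dimension $d$.
Otherwise
\[
\dim F_k/F_{k-1}=\dim IH^{2k}(M,\CC)\qquad\text{for all $k$.}
\]
\item If $\cE$ is empty, for example if $w=1$, then $M$ is smooth and there is
an isomorphism of graded rings
\[
\bigoplus_k F_k/F_{k-1}\cong\bigoplus_k H^{2k}(M,\CC).
\]
It takes the roots of $A_i$ to the Chern roots of the $i$-th universal bundle,
normalized so that all the Chern roots together add up to zero.
\end{enumerate}
\end{theorem}

So the points where a curve meets $E_i$ play the part of Chern roots. The Betti
numbers of $M$, and not only their sum, can be read from the genus zero curves.
We deduce the theorem from Theorem \ref{thm:general}, which treats every
acyclic quiver and every generic stability condition. The proof uses neither
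scattering diagrams nor degeneration formulae. We do not treat quivers with
oriented cycles. When $\cE$ is not empty we identify only the Hilbert function,
and for this we use the theorem of Meinhardt and Reineke \cite{MR}.

Several ingredients will be familiar. The equations for our curves are cluster
exchange relations between polynomials. Benini, Park and Zhao \cite{BPZ} found
these relations in the chiral rings of quiver gauge theories, and they have
been studied in quantum and quasimap cohomology in \cite{HZ} and \cite{ZZ}.
When all $d_i=1$ they are Batyrev's relations \cite{Ba}, and our flatness
argument adapts a standard toric one, compare \cite{Ko}, \cite{FOOO}. We pass
to general $d$ by taking anti-invariants, as Ellingsrud and Str\o mme \cite{ES}
and Franzen \cite{F} do. The idea of avoiding multiple covers by choosing the
contact point is Takahashi's \cite{Ta}, see also \cite{CGKT}. What is new here,
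as far as we know, is the identification of the resulting flat family with the
curves of \cite{GPS}, and the computation of its special fibre in all classes.

\section{The scheme of polynomial curves}

Until \S4, $Q$ is any connected acyclic quiver with at least two vertices, and
$d\in\ZZ_{>0}^{Q_0}$. Sums and products over $i\to j$ run over arrows. Put
\[
a(e,e')=\sum_{i\to j}e_ie'_j,\qquad \langle e,e'\rangle=e\cdot e'-a(e,e').
\]
Fix $\theta\in\ZZ^{Q_0}$ with $\theta\cdot d=0$. A representation of dimension
$d$ is semistable (stable) if $\theta\cdot e\le0$ ($<0$) for the dimension
vector $e$ of every proper non-zero subrepresentation. Let $M$ be the projective
moduli space of semistable representations \cite{K}. We set
$\Omega_d(u)=\sum_k\dim IH^{2k}(M,\CC)u^k$ if there is a stable representation,
and $\Omega_d=0$ if not. Let
\[
\cE=\{e\in\NN^{Q_0}\,|\,e\le d,\ e\ne0,d,\ \theta\cdot e=0\}.
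\]
We assume that $\theta$ is \emph{generic}, meaning that $a(e,e')=a(e',e)$ for
all $e,e'\in\cE\cup\{d\}$. This is automatic if $\cE$ is empty.

\begin{definition}
Let $q=(q_i)$ be a tuple of non-zero elements of a field containing $\CC$, and
put $\sigma_i=(-1)^{\sum_{j\to i}d_j}$. Then $Z(q)$ is the scheme of tuples of
monic polynomials $A_i(t)$ of degrees $d_i$, whose roots have total sum zero,
such that $A_i$ divides
\[
\Phi_i:=\prod_{i\to j}A_j-\sigma_iq_i\prod_{j\to i}A_j
\]
for every $i$. Its ideal is generated by the coefficients of the remainders.
\end{definition}

Writing $\Phi_i=A_iA_i^*$, we see that $Z(q)$ parametrizes polynomial curves in
the cluster variety of $Q$, in the presentation of \cite{BFZ}.

Let $R=\CC[[s]]$ and $K=\CC((s))$. Suppose that $q_i\in K^*$ has valuation
$\theta_i$, and that $q^d:=\prod q_i^{d_i}=1$. For $e\in\cE\cup\{d\}$, the
element $q^e$ is a unit. Let $\bar q^{\,e}\in\CC^*$ be its residue, and put
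\[
\chi(e)=(-1)^{a(d-e,e)}\,\bar q^{\,e}.
\]
Then $\chi(d)=1$. By genericity, $\chi(e+e')=\chi(e)\chi(e')$ whenever all three
terms are defined. We call $q$ \emph{primitive} if $\chi(e)\neq1$ for all
$e\in\cE$.

\begin{theorem}\label{thm:general}
Let $q$ be primitive. The points of $Z(q)$ at which the coefficients of the
$A_i$ are integral over $R$ form an open and closed subscheme, finite over $K$.
Let $\cR$ be the $R$-algebra of functions on this subscheme generated by these
coefficients. Then $\cR$ is free of finite rank, $\cR/s\cR$ is graded, and:
\begin{enumerate}
\item the Hilbert series of $\cR/s\cR$ is $\Omega_d(u)$;
\item if $\cE$ is empty, then $\cR/s\cR\cong H^{2*}(M,\CC)$, with the roots of
the $A_i$ going to the normalized Chern roots of the universal bundles.
\end{enumerate}
\end{theorem}

We begin by giving the roots names. Let $\Gamma$ be the quiver with vertices
$(i,k)$, $1\le k\le d_i$, and with an arrow $(i,k)\to(j,l)$ for each arrow
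$i\to j$ of $Q$. It is connected and acyclic, and $W=\prod\mathfrak S_{d_i}$ acts
on it. A subset $S\subseteq\Gamma_0$ has a dimension vector $e$, and we write
$\theta(S)=\theta\cdot e$ and $q^S=q^e$. Let $\out(S)$ and $\inn(S)$ be the sets
of arrows leaving and entering $S$. They have $a(e,d-e)$ and $a(d-e,e)$
elements, so
\begin{equation}\label{eq:sym}
|\out(S)|=|\inn(S)|\quad\text{whenever }\theta(S)=0.
\end{equation}

Let $\cP=\CC[t_r\,|\,r\in\Gamma_0]/(\sum t_r)$, and put
$A_i=\prod_k(t-t_{(i,k)})$. Then $\cP^W$ is generated by the coefficients of the
$A_i$. The anti-invariants are $\cP^{\sgn}=\Delta\cP^W$, where $\Delta$ is the
product of the Vandermonde determinants. Its degree is
$\nu(d):=\sum\binom{d_i}{2}$. For an arrow $\epsilon:r\to r'$ put
$x_\epsilon=t_r-t_{r'}$, and for a set $X$ of arrows put
$x^X=\prod_{\epsilon\in X}x_\epsilon$. The sign $\sigma_i$ was chosen so that
\[
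\Phi_i(t_r)=x^{\out(r)}-q_ix^{\inn(r)}\qquad\text{for }r=(i,k).
\]
Let $B_K$ be the quotient of $\cP_K=\cP\otimes K$ by these elements.

\begin{lemma}\label{lem:anti}
Every $x_\epsilon$ is invertible in $B_K$. Multiplication by $\Delta$ induces an
isomorphism of $\cP^W_K$-modules $\cO(Z(q))\to B_K^{\sgn}$.
\end{lemma}

\begin{proof}
Order $\Gamma_0$ so that arrows go forwards. Suppose a prime of $B_K$ contains
some $x_\epsilon$, and choose $\epsilon$ with the earliest possible source $r$.
The prime contains $x^{\out(r)}$, hence $x^{\inn(r)}$. This contradicts the
choice of $\epsilon$.

Let $J\subseteq\cP_K^W$ be the ideal of $Z(q)$, and $\tilde J\subseteq\cP_K$ the
ideal defining $B_K$. The element $\Phi_i(t_r)$ is the value at $t_r$ of the
remainder of $\Phi_i$ modulo $A_i$. So $\tilde J\subseteq J\cP_K$, and taking
anti-invariants gives $\tilde J^{\sgn}\subseteq\Delta J$. Conversely, Cramer's
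rule recovers $\Delta$ times each coefficient of the remainder from its values
at the roots of $A_i$. So $\Delta J\subseteq\tilde J^{\sgn}$.
\end{proof}

The lemma holds over any field containing $\CC$. It allows us to multiply the
equations over $r\in S$ and cancel the arrows inside $S$, which gives
\begin{equation}\label{eq:cut}
x^{\out(S)}=q^Sx^{\inn(S)}.
\end{equation}
In particular, the condition $q^d=1$ is necessary for $Z(q)$ to be non-empty.

\section{The degeneration associated to a stability condition}

Suppose first that some $S$ has $\theta(S)>0$ and $\out(S)=\emptyset$. Then $S$
destabilizes every representation, and \eqref{eq:cut} shows that there are no
integral points. So Theorem \ref{thm:general} holds in this case, and from now
on we assume there is no such $S$. As $\Gamma$ is connected, \eqref{eq:sym} then
gives
\begin{equation}\label{eq:closed}
\theta(S)<0\quad\text{whenever $S\ne\emptyset,\Gamma_0$ and $\out(S)=\emptyset$.}
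\end{equation}

We now treat the $x_\epsilon$ as independent variables, and impose the linear
relations between them last. Define $\delta:\ZZ^{\Gamma_0}\to\ZZ^{\Gamma_1}$ by
$(\delta\varphi)_\epsilon=\varphi(r)-\varphi(r')$ for $\epsilon:r\to r'$. Thus
$\delta\one_S=\one_{\out(S)}-\one_{\inn(S)}$. Let $L$ be the cokernel of
$\delta$, of rank $b=|\Gamma_1|-|\Gamma_0|+1$. Extend the notation $q^S$ and
$\theta(S)$ from $\one_S$ to all $\varphi$, and put
\[
T=K[x_\epsilon^{\pm1}]/(x^{\delta\varphi}-q^\varphi\,|\,\varphi\in\ZZ^{\Gamma_0}).
\]
Since $q^d=1$, we have $T=\bigoplus_{\ell\in L}T_\ell$ with each $T_\ell$ of
dimension one. Let $\cC$ be the space of linear forms in the $x_\epsilon$ which
vanish in $\cP$. It has dimension $b$. We have $\CC[x]/(\cC)=\cP$, and
$T/(\cC)=B_K$ by Lemma \ref{lem:anti}. Finally, let $\Lambda\subset T$ be the
$R$-algebra generated by the $x_\epsilon$, and let $\Lambda_0=\Lambda/s\Lambda$.

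Call $n\in\NN^{\Gamma_1}$ \emph{semistable} if there is no $S$ with
$\theta(S)>0$ and $\out(S)\subseteq\supp n$. Equivalently, the representation of
$\Gamma$ of dimension $(1,\dots,1)$ which vanishes exactly on the arrows of
$\supp n$ is semistable. All ordered partitions below have non-empty blocks.

\begin{lemma}\label{lem:alcove}
The semistable vectors in a class $\ell\in L$ are the vertices of a non-empty,
finite, contractible simplicial complex $X_\ell$. Its simplices are the sets of
semistable vectors of the form
\[
\{n,\ n-\delta\one_{S_1},\ \dots,\ n-\delta\one_{S_1\cup\dots\cup S_{k-1}}\},
\]
where $(S_1,\dots,S_k)$ is an ordered partition of $\Gamma_0$ with all
$\theta(S_j)=0$. For any vertex $n$ of $X_\ell$ we have
$\Lambda\cap T_\ell=Rx^n$.
\end{lemma}

\begin{proof}
Choose $n_0$ in the class $\ell$, and consider the polyhedron
\[
\Pi=\{\varphi\in\RR^{\Gamma_0}/\RR\one\,|\,\delta\varphi\le n_0\}.
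\]
It is non-empty because $\Gamma$ is acyclic. Its integral points correspond to
the vectors $n=n_0-\delta\varphi\in\NN^{\Gamma_1}$ of class $\ell$, and
$x^n=q^{-\varphi}x^{n_0}$. So we must maximize $\theta$ on $\Pi$.

Any non-zero $\psi\in\RR^{\Gamma_0}/\RR\one$ is a positive combination of the
functions $\one_S$ for its proper non-empty superlevel sets $S$, and
$\delta\psi>0$ on $\out(S)$ for each of these. If $\delta\psi\le0$, then
\eqref{eq:closed} gives $\theta(\psi)<0$. Hence $\theta$ attains its maximum on
a compact face $\Pi^{\max}$. If $n$ is not semistable, then some
$\varphi+\one_S\in\Pi$ has a larger value of $\theta$. If $n$ is semistable and
$\varphi+\psi\in\Pi$, then $n\ge\delta\psi>0$ on $\out(S)$ for each superlevel
set $S$ of $\psi$, so $\theta(\psi)\le0$. Thus the semistable vectors are the
integral points of $\Pi^{\max}$.

The hyperplanes $\varphi(r)-\varphi(r')\in\ZZ$ cut $\RR^{\Gamma_0}/\RR\one$ into
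alcoves. The faces of the alcoves are the simplices with vertices
$\varphi+\one_{S_1\cup\dots\cup S_j}$, $0\le j<k$, for $\varphi$ integral and
$(S_1,\dots,S_k)$ an ordered partition. Both $\Pi$ and its faces are
subcomplexes. We take $X_\ell=\Pi^{\max}$.
\end{proof}

It follows that $\Lambda$ is free over $R$, that $\Lambda\otimes K=T$, and that
$\Lambda_0=\bigoplus_\ell\Lambda_{0,\ell}$ is a sum of lines. In $\Lambda_0$ we
have
\begin{equation}\label{eq:rel}
x^{\out(S)}=0\ \text{ if }\theta(S)>0,\qquad
x^{\out(S)}=\bar q^{\,S}x^{\inn(S)}\ \text{ if }\theta(S)=0.
\end{equation}
These relations define $\Lambda_0$, since $X_\ell$ is connected. They are
homogeneous by \eqref{eq:sym}, so $\Lambda_0$ is graded.

\begin{lemma}\label{lem:CM}
The ring $\Lambda_0$ is Cohen--Macaulay of dimension $b$.
\end{lemma}

\begin{proof}
Choose $\theta'\in\QQ^{\Gamma_0}$ with $\theta'(\Gamma_0)=0$ and
$\theta'(S)\ne0$ for $S\ne\emptyset,\Gamma_0$, and so close to $\theta$ that
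$\theta'(S)$ has the sign of $\theta(S)$ when the latter is non-zero. Then
\eqref{eq:closed} holds for $\theta'$, so the proof of Lemma \ref{lem:alcove}
applies, and the complexes it produces have no edges. Each class therefore
contains exactly one $\theta'$-semistable vector, which is also
$\theta$-semistable. So $\Lambda_0$ has the same Hilbert function as
$\CC[x]/I'$, where $I'=(x^{\out(S)}\,|\,\theta'(S)>0)$.

Choose weights $\omega\in\QQ^{\Gamma_1}$ with
$\omega\cdot\delta\varphi=\theta'(\varphi)$. By \eqref{eq:rel}, the
$\omega$-initial ideal of the ideal of $\Lambda_0$ contains $I'$, and hence
equals it. Now the $\theta'$-stable representations of $\Gamma$ of dimension
$(1,\dots,1)$ form a smooth projective toric variety of dimension $b$, and
$\CC[x]/I'$ is the Stanley--Reisner ring of its fan, see \cite{Hi} or \cite{F},
\S3.1. The Stanley--Reisner ring of a sphere is Cohen--Macaulay, and this
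property passes from an initial ideal to the ideal. See \cite{HH}, \S8.1 and
\S3.3.
\end{proof}

\begin{lemma}\label{lem:artin}
The ring $B_0:=\Lambda_0/(\cC)$ is finite-dimensional. Hence a basis of $\cC$ is
a regular sequence on $\Lambda_0$.
\end{lemma}

\begin{proof}
As $B_0$ is a graded quotient of $\cP$, we must show that it has no non-zero
point $(t_r)$. Given such a point, partition $\Gamma_0$ into the sets
$S_1,\dots,S_k$ on which $t_r$ is constant, so that $k\ge2$. Then
$x^{\out(S_j)}\ne0$, so $\theta(S_j)\le0$ by \eqref{eq:rel}. These numbers add up
to zero, so they all vanish. By genericity there are as many arrows from $S_1$
to $S_j$ as from $S_j$ to $S_1$. It follows that
$x^{\out(S_1)}=(-1)^{|\inn(S_1)|}x^{\inn(S_1)}$. Comparing with \eqref{eq:rel}
gives $\chi(e)=1$ for the dimension vector $e$ of $S_1$, contrary to
primitivity. The second statement now follows from Lemma \ref{lem:CM}.
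\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, except for (1)]
The ring $B=\Lambda/(\cC)$ is a quotient of $\cP\otimes R$, with generic fibre
$B_K$ and special fibre the local Artinian ring $B_0$. As $R$ is henselian,
$B=B'\times B''$, where $B'$ is local and finite over $R$, and $s$ is invertible
in $B''$. The ring $B'$ is flat over $R$, being the quotient of a flat local
ring by a sequence which is regular on the special fibre (\cite{Ma}, Corollary
to Theorem 22.5). So $B'$ is free, and $B'/sB'=B_0$.

A geometric point of $B_K$ belongs to $B'$ if and only if all the $t_r$ are
integral over $R$ at that point. The idempotent of $B'$ is $W$-invariant, so by
Lemma \ref{lem:anti} it defines an idempotent function on $Z(q)$. This cuts out
the integral points, and their ring of functions is identified with
$(B'\otimes K)^{\sgn}$. The subring $\cR$ corresponds to the image of
$\Delta\cP^W\otimes R$, which is $(B')^{\sgn}$. This is a direct summand of $B'$.
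Therefore $\cR$ is free of finite rank, and
\begin{equation}\label{eq:special}
\cR/s\cR=\cP^W/\{h\,|\,\Delta h=0\text{ in }B_0\}
\ \xrightarrow{\ \Delta\ }\ B_0^{\sgn}
\end{equation}
is an isomorphism. In particular $\cR/s\cR$ is graded.

Now let $\cE$ be empty, so that $B_0=\cP/(x^{\out(S)}\,|\,\theta(S)>0)$. We use
the main theorem of \cite{F}, together with the equality of the Chow ring and
the cohomology ring \cite{KW}. It states that the Chern classes of the universal
bundles generate $H^{2*}(M)$, and that, apart from one linear relation
normalizing these bundles, the relations are generated by the coefficients of
the polynomials $x^{\out(S)}$, $\theta(S)>0$, in a basis of the polynomial ring
over its $W$-invariants. These polynomials are invariant under translation of
the $t_r$, so we may take the linear relation to be $\sum t_r=0$. The
$\cP^W$-linear maps $\cP\to\cP^W$ are exactly the maps
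\[
h\longmapsto\Delta^{-1}\sum_{\tau\in W}\sgn(\tau)\,\tau(gh),\qquad g\in\cP.
\]
So the ideal generated by these coefficients is $\Delta^{-1}$ times the
anti-invariant part of the ideal $(x^{\out(S)}\,|\,\theta(S)>0)$. This is the
ideal in \eqref{eq:special}, which proves (2).
\end{proof}

\section{Cyclic partitions and the derivation of the Betti numbers}

Let $G(u)$ be the Hilbert series of $\cR/s\cR$. We first recall the formula with
which it is to be compared. Let the slope of $e$ be $\theta\cdot e/\sum e_i$.
Define series $H_e(u)$ recursively by
\begin{equation}\label{eq:HN}
\prod_i\prod_{k=1}^{e_i}\frac1{1-u^k}
=\sum u^{-\sum_{i<j}\langle e^i,e^j\rangle}\prod_jH_{e^j}(u),
\end{equation}
where the sum is over decompositions $e=e^1+\dots+e^k$ into non-zero dimension
vectors with strictly decreasing slopes. By the Harder--Narasimhan recursion
\cite{R03}, the stack of semistable representations of dimension $e$ has motive
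$\LL^{-\langle e,e\rangle}H_e(\LL^{-1})$. The Donaldson--Thomas invariants are
defined by the plethystic logarithm of the generating series of these motives.
Meinhardt and Reineke \cite{MR} prove that they are given by the intersection
cohomology of $M$ if stable representations exist, and vanish otherwise. With
$u=y^2$, and $\mu$ the M\"obius function, their theorem reads
\begin{equation}\label{eq:MR}
\frac{(-y)^{\langle d,d\rangle}\,\Omega_d(u)}{1-u}
=\sum_{m,g\ge1}\frac{\mu(m)}m\frac{(-1)^{g-1}}g
\sum_{e^1+\dots+e^g=d/m}\ \prod_{j=1}^g(-y^m)^{\langle e^j,e^j\rangle}H_{e^j}(u^m),
\end{equation}
where the $e^j$ lie in $\cE\cup\{d\}$. (In \cite{MR} the Euler form is assumed
symmetric on all vectors of slope zero. We can arrange this by moving $\theta$ to
a nearby real weight whose rational kernel is spanned by $\cE\cup\{d\}$. This
changes neither $M$ nor any term of \eqref{eq:MR}.)

We work with graded super vector spaces. Generators of symmetric and exterior
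algebras have degree one, and the latter are odd. Hilbert series and traces are
taken with signs. We write $\equiv$ for equality of graded characters.

For $S\subseteq\Gamma_0$, let $\Gamma_S$ be the set of arrows with both ends in
$S$. A vector $n\in\NN^{\Gamma_S}$ determines a representation supported on $S$
as before, vanishing exactly on $\supp n$. Let $N_S$ be the span of the
monomials $x^n$ for which this representation is slope semistable, and put
\[
\cH_S=N_S\otimes\Ext\CC^{\Gamma_S}\otimes\Sym\CC^S.
\]
The permutations of $S$ which preserve the map $S\to Q_0$ act on $\cH_S$. Let
$K_e$ be the anti-invariant part, where $e$ is the dimension vector of $S$.

Given an ordered partition $S_\bullet=(S_1,\dots,S_k)$ of $S$, let $\fw$ be the
set of \emph{forward} arrows, those from $S_i$ to $S_j$ with $i<j$. Let
$N_{S_\bullet}$ be the span of the $x^n$ for which $\fw\subseteq\supp n$ and the
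restriction of $n$ to each block is semistable. If $\Gamma'$ is the set of
arrows joining different blocks, then
\[
N_{S_\bullet}=x^{\fw}\cdot\bigotimes_jN_{S_j}\otimes\Sym\CC^{\Gamma'}.
\]
The Koszul complex shows that
$\Sym\CC^{\Gamma'}\otimes\Ext\CC^{\Gamma'}\equiv\CC$. Hence
\begin{equation}\label{eq:factor}
N_{S_\bullet}\otimes\Ext\CC^{\Gamma_S}\otimes\Sym\CC^S\equiv
u^{|\fw|}\bigotimes_j\cH_{S_j}.
\end{equation}
Here $x^{\fw}$ is regarded as a shift of degree, so that \eqref{eq:factor} also
holds for permutations which permute the blocks.

\begin{lemma}\label{lem:K}
The Hilbert series of $K_e$ is $u^{\nu(e)}H_e(u)$.
\end{lemma}

\begin{proof}
Sorting the representations above by their Harder--Narasimhan filtrations gives
$\Sym\CC^{\Gamma_S}=\bigoplus N_{S_\bullet}$, the sum being over ordered
partitions with strictly decreasing slopes. Tensor with
$\Ext\CC^{\Gamma_S}\otimes\Sym\CC^S$, apply \eqref{eq:factor}, and take
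anti-invariants. The left side gives $u^{\nu(e)}$ times the left side of
\eqref{eq:HN}. By Frobenius reciprocity, the partitions with dimension vectors
$e^1,\dots,e^k$ contribute $u^{|\fw|}\bigotimes K_{e^j}$. Since
\[
|\fw|+\sum_j\nu(e^j)-\nu(e)=-\sum_{i<j}\langle e^i,e^j\rangle,
\]
the Hilbert series of the $K_e$, divided by $u^{\nu(e)}$, satisfy \eqref{eq:HN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, (1)]
By Lemma \ref{lem:artin} we have $B_0\equiv\Lambda_0\otimes\Ext\cC$. There is a
$W$-equivariant exact sequence
$0\to\cC\to\CC^{\Gamma_1}\to\CC^{\Gamma_0}\to\CC\to0$. So by
\eqref{eq:special}, the series $u^{\nu(d)}G(u)/(1-u)$ is the Hilbert series of
\begin{equation}\label{eq:target}
\bigl(\Lambda_0\otimes\Ext\CC^{\Gamma_1}\otimes\Sym\CC^{\Gamma_0}\bigr)^{\sgn}.
\end{equation}

As each $X_\ell$ is contractible, the simplicial chain complex
$C_\bullet=\bigoplus_\ell C_\bullet(X_\ell)\otimes\Lambda_{0,\ell}$ is a finite
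$W$-equivariant resolution of $\Lambda_0$. A $(k-1)$-simplex with a chosen vertex
$n$ is given by $n$ and an ordered partition $S_\bullet$ of $\Gamma_0$ with all
$\theta(S_j)=0$. The other vertices are non-negative exactly when
$\fw\subseteq\supp n$. In that case the representation attached to $n$ is an
iterated extension of its restrictions to the blocks. These all have slope zero,
so $n$ is semistable exactly when they are. Thus such simplices correspond to
the monomials of the spaces $N_{S_\bullet}$.

Write $n=\one_{\fw}+n'$. Moving to the next vertex $n-\delta\one_{S_1}$ rotates
the partition to $(S_2,\dots,S_k,S_1)$ and leaves $n'$ unchanged. It multiplies
the orientation by $(-1)^{k-1}$, and
$x^n=\bar q^{\,S_1}x^{n-\delta\one_{S_1}}$ in $\Lambda_0$. Therefore $C_{k-1}$
is the space of coinvariants of $\bigoplus_{S_\bullet}N_{S_\bullet}$ under the
operator $\rho$ which rotates the partition, fixes $n'$, and multiplies by
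$(-1)^{k-1}\bar q^{\,S_1}$. Note that $\rho^k=1$, and that $\rho$ commutes with
$W$.

Replace $\Lambda_0$ by $\bigoplus N_{S_\bullet}$ in \eqref{eq:target}. By
\eqref{eq:factor}, the result has the same character for $\rho$ as
\[
\mathcal K_k=\bigoplus_{e^1+\dots+e^k=d}u^{|\fw|}\,K_{e^1}\otimes\dots\otimes K_{e^k},
\qquad e^j\in\cE\cup\{d\}.
\]
The element of $W$ which moves the first block past the others has sign
$(-1)^{e^1\cdot(d-e^1)}$. So $\rho$ acts on $\mathcal K_k$ as the cyclic shift of
super vector spaces, multiplied by
\[
(-1)^{k-1}\,\bar q^{\,e^1}(-1)^{e^1\cdot(d-e^1)}
=(-1)^{k-1}\,\chi(e^1)\,(-1)^{\langle d-e^1,e^1\rangle}.
\]
The last two factors are multiplicative in $e^1$, by genericity. We have shown
that
\begin{equation}\label{eq:traces}
\frac{u^{\nu(d)}G(u)}{1-u}=\sum_{k\ge1}\frac{(-1)^{k-1}}k
\sum_{j\in\ZZ/k}\operatorname{tr}(\rho^j\,|\,\mathcal K_k).
\end{equation}

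Write $k=mg$. The elements of order $m$ in $\ZZ/k$ are the $gh$ with
$h\in(\ZZ/m)^\times$. Only sequences of period $g$ contribute to the trace of
$\rho^{gh}$, and for these $e^1+\dots+e^g=d/m=:f$. By Lemma \ref{lem:K}, the
shift has trace $\prod_{j\le g}u^{m\nu(e^j)}H_{e^j}(u^m)$. The scalar is
\[
(-1)^{(k-1)gh}\,\chi(f)^h\,(-1)^{h(m-1)\langle f,f\rangle}
=(-1)^{k-g}\,\chi(f)^h\,(-1)^{(m-1)\langle f,f\rangle},
\]
since $h$ is odd when $m$ is even. Because $q$ is primitive, $\chi(f)$ is a
primitive $m$-th root of unity. Hence
\[
\sum_{h\in(\ZZ/m)^\times}\chi(f)^h=\mu(m).
\]

It remains to collect exponents and signs. The form $a$ is symmetric on the
$e^j$, so $2|\fw|=a(d,d)-m\sum_{j\le g}a(e^j,e^j)$. This gives
\[
2\Bigl(|\fw|+m\sum_{j\le g}\nu(e^j)-\nu(d)\Bigr)
=m\sum_{j\le g}\langle e^j,e^j\rangle-\langle d,d\rangle.
\]
Also, modulo $2$,
\[
\langle d,d\rangle+(m-1)\langle f,f\rangle=(m^2+m-1)\langle f,f\rangle
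\equiv\sum_{j\le g}\langle e^j,e^j\rangle.
\]
So multiplying \eqref{eq:traces} by $(-y)^{\langle d,d\rangle}u^{-\nu(d)}$ turns
its right side into the right side of \eqref{eq:MR}. Thus $G=\Omega_d$.
\end{proof}

\begin{remark}
The way in which a primitive character of a cyclic group produces the plethystic
logarithm is familiar from Klyachko's description of the free Lie algebra
\cite{Kl}. Here the character is supplied by the contact point of the curve.
\end{remark}

\section{The enumerative interpretation on surfaces}

We return to the notation of the introduction. The quiver $Q$ is connected and
acyclic, because the $v_i$ span $\RR^2$ and lie in an open half-plane. We have
\[
a(e,e')-a(e',e)=\det(v(e),v(e')),\qquad
\kappa_i=\sum_{i\to j}d_j-\sum_{j\to i}d_j.
\]
So $\kappa\cdot e=0$ exactly when $v(e)$ is parallel to $v_{\out}$. The weight
$\theta=\kappa$ is therefore generic, and our two definitions of $\cE$ agree.
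For $e\in\cE\cup\{d\}$ write $v(e)=-w_ev_{\out}$.

Write $z^m$, $m\in(\ZZ^2)^*$, for the characters of the torus. Put
$u_i=\det(v_i,\cdot)$ and $u_{\out}=\det(v_{\out},\cdot)$. These give coordinates
on the open orbits of the corresponding divisors. Let $c_i=z^{u_i}(p_i)$. The
surface $Y\setminus D$ is the union of the torus and the curves
$E_i\setminus D$. If $m_i(v_i)=1$, then $z^{m_i}$ and $(z^{u_i}-c_i)/z^{m_i}$ are
coordinates along $E_i\setminus D$. The possible contact points for $e$ will be
the solutions of
\begin{equation}\label{eq:menelaus}
(-1)^{a(e,e)}\,c^e\,z^{u_{\out}}(P)^{w_e}=1.
\end{equation}

\begin{proposition}\label{prop:surface}
For any point $P$ of the open orbit of $D_{\out}$, there is
$q\in(\CC^*)^{Q_0}$ such that $f\mapsto(A_i)$ is an isomorphism of schemes
$Z\to Z(q)$. For $e\in\cE\cup\{d\}$, the number $(-1)^{a(d-e,e)}q^e$ is the left
side of \eqref{eq:menelaus}.
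\end{proposition}

\begin{proof}
Let $f$ be a point of $Z$ with values in a $\CC$-algebra. The divisor of $z^m$ on
$Y\setminus D$ is $\sum m(v_j)E_j$. So $f^*z^m$ and $\prod A_j^{m(v_j)}$ have the
same divisor on $\AA^1$. Both have order $w\,m(v_{\out})$ at infinity. Hence
\begin{equation}\label{eq:param}
f^*z^m=\gamma^m\prod_jA_j^{m(v_j)}
\end{equation}
for a point $\gamma$ of the torus. The condition $f(\infty)=P$ says that
$\gamma^{u_{\out}}=z^{u_{\out}}(P)$. If $m(v_{\out})=1$, then $z^m$ is a local
equation for $D_{\out}$, and the normalization of $t$ fixes $\gamma^m$. Thus
$\gamma$ is a fixed complex point. Since $z^{u_i}=c_i$ along $E_i\setminus D$,
taking $m=u_i$ in \eqref{eq:param} shows that $A_i$ divides $\Phi_i$, with
\[
q_i=\sigma_ic_i\gamma^{-u_i}.
\]

Conversely, take a point of $Z(q)$. The $A_i$ are pairwise comaximal, as we may
check over algebraically closed fields. If $i$ and $j$ are joined by an arrow,
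this is Lemma \ref{lem:anti}. If not, then $v_i=v_j$ and $c_i\ne c_j$. In that
case $\Phi_i-\Phi_j$ is a non-zero multiple of $\prod_{k\to i}A_k$, which does not
vanish at any root of $A_i$. Now define $f$ by \eqref{eq:param}. Near the zeros
of $A_i$, the function $f^*z^{m_i}$ is a unit times $A_i$, and $f^*z^{u_i}-c_i$
is divisible by $A_i$. So $f$ extends there as a map to $Y\setminus D$, and
$f^*E_i$ is cut out by $A_i$. It also extends over infinity, with contact order
$w$ at $P$. The two constructions are inverse to each other.

Finally, $\prod\sigma_i^{e_i}=(-1)^{a(d,e)}$ and $\sum e_iu_i=-w_eu_{\out}$. These
give the last statement.
\end{proof}

Since $Z(q)$ is empty unless $q^d=1$, the contact point must satisfy
\eqref{eq:menelaus} for $e=d$. The same argument applies to any $e\in\cE$, after
discarding the vertices with $e_i=0$. If the $c_i$ are general, the primitive
points are those at which the left side of \eqref{eq:menelaus} for
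$e=d/\gcd(d)$ has order exactly $\gcd(d)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $q$ be as in Proposition \ref{prop:surface}, and put
$q_i(s)=s^{\kappa_i}q_i$. As $P$ is primitive, so is $q(s)$. The substitution
$A_i(t)\mapsto s^{d_i}A_i(t/s)$ identifies $Z\times_\CC K$ with $Z(q(s))$, and
takes every complex point of $Z$ to an integral point. By Theorem
\ref{thm:general} there are finitely many of these. So $Z$ is finite, and all
points of $Z(q(s))$ are integral. The substitution multiplies a coefficient of
degree $k$ by $s^k$. Therefore $\cR=\sum_ks^kF_k\otimes R$ is the Rees algebra of
the filtration, and $\cR/s\cR=\bigoplus F_k/F_{k-1}$. Statements (1) and (2) now
follow from Theorem \ref{thm:general}.

If some $f$ had degree $m>1$ onto its image, then the normalization of the image
would be a curve through $P$ with degrees $d/m$. So $P$ would satisfy
\eqref{eq:menelaus} for $e=d/m$, and would not be primitive.
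\end{proof}

\begin{remark}
Suppose $\cE$ is empty. The invariant $N$ of \cite{GPS} is the virtual number of
genus zero relative stable maps in our class, with full tangency to $D_{\out}$,
to the complement of the nodes of $D$. No component of such a map can cover a
component of $D$. So each non-constant component misses all components of $D$
other than $D_{\out}$, and its degrees on the $E_i$ form a vector in
$\cE\cup\{d\}$. Hence there is only one non-constant component, and stability
leaves no room for contracted or rubber components. The moduli space is thus the
disjoint union of the stacks $[Z/\mu_w]$ over the $w$ contact points. It has the
expected dimension zero, so Theorem \ref{thm:main} gives
\[
N=\operatorname{length}Z=\dim H^*(M,\CC).
\]
For complete bipartite quivers this is \cite{RW}, Corollary 9.1, which now
appears as the constancy of length in a flat family.

For general $d$, Bousseau \cite{B20}, \S8, identifies $\Omega_d$, up to
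normalization, with a BPS polynomial assembled from log Gromov--Witten
invariants of all genera. By Theorem \ref{thm:main}, this polynomial is the
Hilbert series of the rational curves through a single primitive point.
\end{remark}

\begin{example}
Let $Q$ have three arrows $1\to2$, and let $d=(2,2)$. Then $M\cong\PP^5$ and
$\cE=\{(1,1)\}$. The point $q=(1,1)$ is primitive, and the equations say that
$A_1$ divides $A_2^3-1$ and $A_2$ divides $A_1^3-1$. One checks directly that
\[
A_1=t^2+\alpha t+\alpha^2,\qquad A_2=t^2-\alpha t+\alpha^2,\qquad 8\alpha^6=-1,
\]
are solutions. By the theorem there are no others. So
$\cO(Z)=\CC[\alpha]/(8\alpha^6+1)$, with associated graded ring
$\CC[\alpha]/(\alpha^6)$. At the non-primitive point $q=(1,-1)$ one finds instead
a one-parameter family of double covers, $A_1=t^2+\alpha$, $A_2=A_1+1$.
\end{example}

\begin{example}
The scheme structure on $Z$ matters even when $(Y,D)$ is general. Take
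$v_1=(1,0)$, $v_2=(1,5)$ and $d=(5,2)$. Then $w=1$, and the pair has no moduli,
since the torus acts transitively on the choices of $(p_1,p_2)$. For $q=(1,-1)$
the equations say that $A_1$ divides $A_2^5-1$ and $A_2$ divides $A_1^5-1$.
Modulo $\varepsilon^2$ they have the solution
\[
A_1=t^5+\tfrac52\varepsilon t^3+1,\qquad A_2=t^2+\varepsilon.
\]
So $Z$ is not reduced. At $\varepsilon=0$, the two coordinates along $E_2$ vanish
at $t=0$ to orders $2$ and $3$, and the curve has a cusp. This may be compared
with the non-semisimple quantum cohomology of Kronecker moduli found in the
appendix to \cite{BGLLRX}.
\end{example}

We close with the torus fixed points considered in \cite{RSW}. Suppose that all
$d_i=1$, that $\theta=\kappa$ and that $\cE$ is empty. The fixed points in $M$ of
the torus scaling the arrows are the stable spanning trees of $Q$. With $q(s)$
as above, we can form $\Lambda$ over $\CC[s]$ rather than $R$, and it is then a
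graded ring. By Lemma \ref{lem:artin} it is finite and free over
$\CC[s]\otimes\Sym\cC$. We obtain a finite flat cover of the affine space
$\AA^1\times\cC^*$, whose fibre over $(1,0)$ is $Z(q)$. Over $s=0$ the cover is a
union of coordinate subspaces, one for each stable tree, and so its general
fibre there is the set of stable trees. Join a general point of $\{s=0\}$ to
$(1,0)$ by a path which avoids the branch locus except possibly at its end.
Lifting this path assigns a curve to each stable tree, and each curve occurs as
many times as its multiplicity in $Z(q)$. This matching depends on the path, and
we do not have a combinatorial rule for it.

\end{document}
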